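\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathsf X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dist}{\mathbf d}
\renewcommand{\d}{\mathsf d}
\newcommand{\h}{\mathsf h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\bell}{\mathrm B}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\nor}[1]{\left\|#1\right\|}
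\newcommand{\nH}[1]{\left\|#1\right\|_{\HH}}

\title{The Kato square root problem on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B44. Secondary 42B20, 53C23, 60H07.}
\keywords{Kato square root problem; Riesz transforms; metric measure spaces; dimension-free estimates.}

\begin{document}

\begin{abstract}
We prove the Kato square root estimate on every $\RCD(K,\infty)$ space, for divergence form operators whose bounded measurable complex coefficients are the sum of a scalar function and a Hilbert--Schmidt field. The constants depend only on ellipticity and on the bound for the coefficients. This gives a Kato theorem on Wiener space and on Hilbert spaces with a log-concave measure, and a dimension-free one on $\R^n$. For general bounded coefficients no such uniform estimate holds. The proof combines a quadratic Bellman functional with a Lusin-type approximation, and uses neither doubling nor Poincar\'e inequalities.
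\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On an $\RCD(K,\infty)$ space $(\X,\dist,\mm)$, the Riesz transform of the Laplacian is bounded on $L^p$ with constants that do not depend on the space. Carbonaro, Tamanini and Trevisan \cite{CTT} proved this with a Bellman function, and proposed to explore both the reach of such arguments and the consequences for elliptic equations. Here we replace the Laplacian by
\[
L=L_A=\d^*A\,\d ,
\]
where $A$ is a bounded measurable field of complex endomorphisms of the cotangent module. Boundedness of the Riesz transform is then hard already for $p=2$, where it is known as the Kato square root problem. We solve it, with no bound on the dimension, for coefficients that satisfy $\mm$-a.e.
\begin{equation}\label{eq:A}
A=a\Id+T,\qquad |a|+|T|_{\HS}\le\Lambda,\qquad \Re\langle A\xi,\xi\rangle\ge\lambda|\xi|^2 .
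\end{equation}
Here $a$ is a complex function, $|\cdot|_{\HS}$ is the pointwise Hilbert--Schmidt norm and $\lambda>0$. No regularity or smallness is required of $a$ or $T$. We write $\nor{\cdot}$ for $L^2$ norms and put $K_-=\max\{0,-K\}$.

\begin{theorem}\label{thm:main}
Let $(\X,\dist,\mm)$ be an $\RCD(K,\infty)$ space, let $A$ satisfy \eqref{eq:A} and let $\kappa\ge K_-$. Then the domain of $\sqrt{\kappa+L_A}$ is $W^{1,2}(\X)$, and
\[
C^{-1}\big(\nor{\d f}+\sqrt\kappa\nor f\big)\le\big\|\sqrt{\kappa+L_A}\,f\big\|\le C\big(\nor{\d f}+\sqrt\kappa\nor f\big)
\qquad\text{for all } f\in W^{1,2}(\X),
\]
where $C$ depends only on $\lambda$ and $\Lambda$.
\end{theorem}

In finite dimension every bounded elliptic $A$ satisfies \eqref{eq:A}. If $|T|_{\HS}$ is replaced by the operator norm, the theorem is false, even for Gaussian measures (Section \ref{sec:counter}). As a consequence of Theorem \ref{thm:main}, square roots and Riesz transforms are stable under rough perturbations. This is of interest also for real symmetric coefficients, for which the theorem itself is elementary.

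\begin{corollary}\label{cor:stab}
In the setting of Theorem \ref{thm:main}, let $A'=a'\Id+T'$ also satisfy \eqref{eq:A}, and let $|a-a'|+|T-T'|_{\HS}\le\varepsilon$ a.e. Then, with $C=C(\lambda,\Lambda)$,
\[
\big\|\sqrt{\kappa+L_A}\,f-\sqrt{\kappa+L_{A'}}\,f\big\|\le C\varepsilon\big(\nor{\d f}+\sqrt\kappa\nor f\big).
\]
If $\kappa>0$, also $\|\d(\kappa+L_A)^{-1/2}-\d(\kappa+L_{A'})^{-1/2}\|_{L^2\to L^2}\le C\varepsilon$.
\end{corollary}

\subsection{Related literature}

Dimension-free bounds for Riesz transforms under curvature conditions go back to Meyer \cite{Meyer} on Wiener space and to Bakry \cite{Bakry}. They were extended to $\RCD(K,\infty)$ spaces in \cite{CTT,EXK}. Recently Chen, Jiang, Li and Li \cite{CJLL} removed the curvature assumption for $1<p\le2$; see Ouhabaz \cite{Ouhabaz} for related weak type estimates for elliptic operators. For a self-adjoint operator the case $p=2$ is an integration by parts, and it is the starting point of the $L^p$ theory.

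Without self-adjointness, the case $p=2$ is the question raised by Kato \cite{Kato}. McIntosh \cite{Mc72} showed that the answer is negative for abstract forms. It is positive for elliptic operators on $\R$, by Coifman, McIntosh and Meyer \cite{CMM}, and on $\R^n$, by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. Extensions to manifolds include \cite{AKM,Morris,BM,Bandara,BR}; for instance, \cite{BM} assumes bounds on the Ricci curvature and on the injectivity radius. The arguments in dimension greater than one rest on dyadic cubes, doubling and Poincar\'e inequalities, and their constants depend on the dimension.

The closest result in infinite dimension is due to Maas and van Neerven \cite{MvN}. They treat \emph{constant} non-symmetric coefficients on abstract Wiener spaces, and show that the problem is then equivalent to its restriction to linear functions. We know of no earlier Kato theorem for variable measurable coefficients in infinite dimension, nor of a dimension-free one for $-\operatorname{div}(a\nabla)$ on $\R^n$.

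\subsection{Comments on our proof technique}

The Hodge energy of a $1$-form $\eta$ measures how far it is from being constant. The energy $\nor{\d^*A\eta}^2+\nor{\d\eta}^2$ measures how far it is from the differential of an $L$-harmonic function. We couple the two in a quadratic minimization problem $\bell_t(\xi)$, which is monotone in the scale $t$. Monotonicity gives a square function bound for the minimizers $S_t\xi$.

To reach the forms we are interested in, we invert $S_t$ at each scale. The preimages vary with $t$, so the square function bound has to be extended to families of forms. We do this by a pointwise Gram--Schmidt procedure, and this is where \eqref{eq:A} is used. The energy of the preimages is then controlled by a hole-filling iteration in frequency. In place of cubes we use weights with Lipschitz logarithm, which we obtain from the dimension-free Harnack inequality. The Euclidean theorem is not used.

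Several ingredients have well-known ancestors. The functional $\bell_t$ is inspired by the Bellman functions for matrix Carleson embeddings \cite{NPTV,CT} and by the monotone quantities of quantitative homogenization \cite{AKMo}. Its competitor is the test function of \cite{AHLMT}. Lemma \ref{lem:rellich} is a resolvent form of the commutator identity of Ambrosio and Trevisan \cite{AT}. Lemma \ref{lem:lusin} is based on a version of Peetre's maximal function \cite{Peetre}, and the use of the Harnack inequality for Lipschitz approximation comes from \cite{ABT}. Exponential weights are used as in the Agmon--Davies method, and hole filling is due to Widman \cite{Widman}.

\subsection{Further questions}

\begin{enumerate}
\item We do not determine the largest operator ideal that can replace the Hilbert--Schmidt class in \eqref{eq:A}. The Macaev ideal is a natural candidate.
\item We only treat $p=2$. It would be interesting to find the exponents for which the Riesz transform of $L_A$ has dimension-free $L^p$ bounds when $A$ is complex.
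\end{enumerate}

\subsection{Structure of the paper}

Section \ref{sec:notation} collects the calculus we need and introduces the weights and the Bellman functional. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and Corollary \ref{cor:stab} in Section \ref{sec:stab}. Section \ref{sec:examples} contains examples and the counterexample mentioned above.

\section{Notation and basic facts}\label{sec:notation}

Until the last step of the proof of Theorem \ref{thm:main} we assume $K=-1$. Functions and forms are complex valued. We write $\langle\xi,\eta\rangle$ and $\xi\cdot\eta$ for the pointwise Hermitian and bilinear products, and $(\xi,\eta)$ for the $L^2$ product. For a $\CC^n$-valued function $c$ we put $|\d c|^2=\sum_l|\d c_l|^2$. Constants in $\lesssim$ and $\approx$ depend only on $\lambda$ and $\Lambda$.

\subsection{Accretive operators}

The operator $L$ is defined by the closed sectorial form $(A\d f,\d g)$ on $W^{1,2}(\X)$. The coefficients $A^*$ of its adjoint also satisfy \eqref{eq:A}. We have $\|(1+t^2L)^{-1}\|\le1$, and hence $\|t^2L(1+t^2L)^{-1}\|\le2$. The operator $M=1+L$ is maximal accretive and sectorial of angle less than $\pi/2$, so it satisfies quadratic estimates \cite{Mc86}:
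\begin{equation}\label{eq:mcintosh}
\big\|\sqrt Mf\big\|^2\approx\int_0^\infty\nor{tM(1+t^2M)^{-1}f}^2\frac{dt}t ,
\end{equation}
and $f\in D(\sqrt M)$ exactly when the integral is finite.

\subsection{$\RCD$ spaces}

We use the calculus of \cite{Gigli}, which is summarized in \cite[Section 2]{CTT}. The measure $\mm$ has full support. We let $\cL=-\Delta=\d^*\d$ and $\h_s=e^{-s\cL}$.

\subsubsection*{Heat flow}
A bounded locally Sobolev function with bounded differential has a Lipschitz representative \cite{AGS}. Moreover,
\begin{align}
|\d\h_sc|&\le e^s\,\h_s|\d c| &&\text{for } c\in W^{1,2}(\X;\CC^n),\label{eq:BE}\\
\nor{\d\h_sb}_\infty&\lesssim(1+s^{-1/2})\nor b_\infty &&\text{for } b\in L^2\cap L^\infty,\label{eq:lip}\\
(\h_sf(y))^2&\le\h_s(f^2)(x)\exp\big((1+\tfrac1{2s})\dist(x,y)^2\big) &&\text{for } f\ge0,\label{eq:harnack}\\
\big\|\sup\nolimits_s\h_s|f|\big\|&\lesssim\nor f.\label{eq:max}
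\end{align}
Inequality \eqref{eq:BE} is proved in \cite{Savare} for real functions, and the vector case follows from Minkowski's inequality. For \eqref{eq:lip} see \cite{AGS}. Inequality \eqref{eq:harnack} is Wang's Harnack inequality \cite{Wang}, proved in this setting in \cite{Li}, and \eqref{eq:max} is Stein's maximal theorem \cite{Stein}.

\subsubsection*{Forms}
Let $\HH=H^{1,2}_{\mathrm H}(T^*\X)$ be the closure of the test $1$-forms in the norm
\[
\nH\xi=\nor{D\xi},\qquad D\xi=(\d\xi,\d^*\xi,\xi).
\]
The associated operator is $\vec\cL=1+\Delta_{\mathrm H}$. We denote by $D(\d)$ the closure of $\HH$ in the graph norm of the exterior differential. If $f\in W^{1,2}(\X)$, then $\d f\in D(\d)$ and $\d\d f=0$. If $f\in D(\cL)$, then $\d f\in\HH$ and $\nabla\d f=\Hess f$ is symmetric.

We use the Bochner formula in the following form \cite[Section 3.6]{Gigli}. The measure-valued sesquilinear form $\mathbf R(\xi,\eta)=\mathbf{Ric}(\xi,\eta)+\langle\xi,\eta\rangle\mm$ on $\HH$ is non-negative, it satisfies $\mathbf R(c\xi,\eta)=c\,\mathbf R(\xi,\eta)$ for test functions $c$, and
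\begin{equation}\label{eq:bochner}
\nH\xi^2=\nor{\nabla\xi}^2+\mathbf R(\xi,\xi)(\X).
\end{equation}
If $\xi,\eta\in\HH$ are bounded, then $\xi\cdot\eta\in W^{1,2}(\X)$ and the product rule holds. For every $\xi\in\HH$ we have $|\xi|\in W^{1,2}(\X)$ and $|\d|\xi||\le|\nabla\xi|$, see \cite{DGP}.

\begin{lemma}[products]\label{lem:products}
\begin{enumerate}[i)]
\item If $\xi_1,\dots,\xi_n\in\HH$ and $c\in W^{1,2}(\X;\CC^n)$ are bounded, then $\sum c_l\xi_l\in\HH$ and
\begin{equation}\label{eq:products}
\Big\|\sum_lc_l\xi_l\Big\|_{\HH}\le\nor c_\infty\Big(\sum_l\nH{\xi_l}^2\Big)^{1/2}+\Big\|\sum_l\d c_l\otimes\xi_l\Big\|.
\end{equation}
\item The spaces $\HH$, $D(\d)$ and $D(\d^*)$ are stable under multiplication by bounded Lipschitz functions. Here and in i), $\d(c\xi)=c\,\d\xi+\d c\wedge\xi$ and $\d^*(c\xi)=c\,\d^*\xi-\d c\cdot\xi$.
\item For $\xi\in\HH$ and $R>0$, the form $\xi^R=\min\{1,R/|\xi|\}\xi$ satisfies $\nH{\xi^R}\le3\nH\xi$.
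\end{enumerate}
\end{lemma}

\begin{proof}
The matrix of measures $\mathbf R(\xi_l,\xi_m)$ is positive semidefinite. So, for test functions $c_l$,
\[
\sum_{l,m}c_l\bar c_m\mathbf R(\xi_l,\xi_m)\le|c|^2\sum_l\mathbf R(\xi_l,\xi_l).
\]
Together with \eqref{eq:bochner} and the Leibniz rule for $\nabla$, this gives \eqref{eq:products}. For general $c$, apply this to $\h_sc$ and use weak compactness in $\HH$ as $s\to0$. The Leibniz rules pass to the limit as well. Statement ii) follows for test forms from i) by cutting off $c$, and then for $\HH$ and $D(\d)$ by density. For $D(\d^*)$ it follows by duality. For test forms, iii) is i) with $c=(1-R/|\xi|)_+$, and the general case follows by density and weak compactness.
\end{proof}

The next identity replaces a scalar coefficient by a Hessian, which is a Hilbert--Schmidt field.

\begin{lemma}\label{lem:rellich}
Let $b\in L^2(\X)$ with $|b|\le\Lambda$, let $0<t\le1$ and put $b_t=(1+t^2\cL)^{-1}b$. For bounded $\xi\in\HH$ there are forms $\rho,\rho'$ with $\nor\rho+\nor{\rho'}\lesssim t\nH\xi$ such that, in the dual of $W^{1,2}(\X)$,
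\begin{align}
\d^*(b\xi)&=b_t\,\d^*\xi-\d b_t\cdot\xi-t^2\d^*\big((\Hess b_t)\xi\big)+\d^*\rho\label{eq:rellich1}\\
&=b_t\,\d^*\xi-(1+t^2\cL)(\d b_t\cdot\xi)+\d^*\rho'.\label{eq:rellich2}
\end{align}
\end{lemma}

\begin{proof}
Put $w=t^2b_t$, so that $b=b_t+\cL w$. Since $b_t=\int_0^\infty e^{-s}\h_{st^2}b\,ds$, we have $|b_t|\le\Lambda$, and $|\d w|\lesssim t$ by \eqref{eq:lip}. For a test function $\psi$, integration by parts gives
\begin{align*}
\int\cL w\;\xi\cdot\d\psi\,d\mm&=\int\nabla_{\d w}\xi\cdot\d\psi+\Hess\psi(\d w,\xi)\,d\mm,\\
\int\d^*\xi\;\d w\cdot\d\psi\,d\mm&=\int\Hess w(\xi,\d\psi)+\Hess\psi(\xi,\d w)\,d\mm.
\end{align*}
Subtracting, we get \eqref{eq:rellich1} with $\rho=\nabla_{\d w}\xi+(\d^*\xi)\d w$. Identity \eqref{eq:rellich2} follows because $|\d(\d w\cdot\xi)-(\Hess w)\xi|\le|\d w||\nabla\xi|$.
\end{proof}

\subsection{Weights and a Lusin-type approximation}

Let $\tau\in(0,1]$ be a small number. It will be fixed in terms of $\lambda$ and $\Lambda$ after Lemma \ref{lem:inverse}, and until then implicit constants do not depend on it. We put
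\[
t_k=4^{-k}\tau,\qquad k\ge0 .
\]
For $0<t\le\tau$, a \emph{$t$-weight} is a Lipschitz function $\omega:\X\to(0,1]$ with $t|\d\omega|\le4\tau\omega$. A $t$-weight is also a $t'$-weight for $t'\le t$.

\begin{lemma}[Lusin-type approximation]\label{lem:lusin}
Let $0<t\le\tau$, $r=t/\tau$ and $c\in W^{1,2}(\X;\CC^n)$. There are $g\in W^{1,2}(\X;\CC^n)$ and a $t$-weight $\delta\ge r$ with
\begin{equation}\label{eq:lusin}
\nor{c-g}+\nor{\delta-r}\lesssim r\nor{\d c}
\end{equation}
and with the following properties.
\begin{enumerate}[i)]
\item For every $z\in\CC^n$, the function $\min\{1,|g-z|+\delta\}$ is a $t$-weight.
\item If $|c|\le1$, there is a Lipschitz $c'\in W^{1,2}(\X;\CC^n)$ with
\[
|c'|\le1,\qquad t|\d c'|\le4\delta,\qquad|c-c'|\le|c-g|+\delta .
\]
If $c$ takes values in $[0,1]$, or is zero, then the same holds for $c'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=\one_{[0,r^{-2}]}(\cL)c$, so that $\nor{c-g}\le r\nor{\d c}$. Define
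\[
\delta(x)=\max\Big\{r,\ \operatorname*{ess\,sup}_{y}\,e^{-3\dist(x,y)/r}\min\{1,r|\d g|(y)\}\Big\}.
\]
Then $r|\d\delta|\le3\delta$, and $r|\d g|\le\delta$ a.e.\ on $\{\delta<1\}$. This gives i). It also gives ii), with $c'=(1-\delta)\pi(g)$, where $\pi$ is the nearest point projection onto the unit ball, or onto $[0,1]$.

To estimate $\delta$, write $g=\h_{mr^2}g_m$ for each integer $m\ge1$, where $g_m=e^{mr^2\cL}g$ satisfies $\nor{\d g_m}\le e^m\nor{\d c}$. Let $(m-1)r\le\dist(x,y)<mr$. If $m-1\ge r^{-2}$, then $e^{-3\dist(x,y)/r}\le r$. Otherwise $mr^2\le2$, and \eqref{eq:BE} and \eqref{eq:harnack} give, for a.e.\ such $y$,
\[
|\d g|^2(y)\le e^{4+3m}\,\h_{mr^2}(|\d g_m|^2)(x).
\]
Hence $(\delta-r)^2\le r^2\sum_me^{10-3m}\h_{mr^2}(|\d g_m|^2)$. The integral of the right-hand side is at most $r^2\nor{\d c}^2\sum_me^{10-m}$.
\end{proof}

\subsection{Local resolvents}\label{sec:resolvents}

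All the resolvents below fit in one scheme. Let $\cD$ be a closed operator between finite sums of $L^2$ spaces of functions and forms. Assume that its domain is stable under multiplication by bounded Lipschitz functions $c$, and that $|[\cD,c]U|\lesssim|\d c||U|$. Let $B=B_0\oplus B_1$ act pointwise, with $|B|\lesssim1$ and $\Re B\gtrsim1$. For $0<t\le\tau$ write $\hat U=(U,t\cD U)$. By the Lax--Milgram lemma, each \emph{datum} $Z=(Z^0,Z^1)$ in $L^2$ has a unique \emph{solution} $U\in D(\cD)$ of
\[
(B\hat U,\hat W)=(Z,\hat W)\qquad\text{for all }W\in D(\cD).
\]

\begin{lemma}[locality]\label{lem:local}
\begin{enumerate}[i)]
\item Let $c_1,\dots,c_n$ be bounded Lipschitz functions. If $U_l$ has datum $Z_l$ and $U$ has datum $\sum c_lZ_l$, then
\[
\Big\|\hat U-\sum_lc_l\hat U_l\Big\|\lesssim t\Big\|\sum_l[\cD,c_l]U_l\Big\|+t\Big\|\sum_l|\d c_l|\,|Z_l^1-tB_1\cD U_l|\Big\|.
\]
\item Let $\tau$ be small and let $\omega$ be a $t$-weight. If $U$ has datum $Z$ and $U'$ has datum $\omega Z$, then $\|\omega\hat U\|\lesssim\nor{\omega Z}$ and $\|\hat U'-\omega\hat U\|\lesssim\tau\nor{\omega Z}$.
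\end{enumerate}
\end{lemma}

\begin{proof}
Put $W=\sum c_lU_l-U$. Testing the equation of $U_l$ with $\bar c_lW$ and that of $U$ with $W$, we find
\[
(B\hat W,\hat W)=\sum_l\big(Z^1_l-tB_1\cD U_l,\,t[\cD,\bar c_l]W\big)+\Big(tB_1\sum_l[\cD,c_l]U_l,\,t\cD W\Big).
\]
This proves i), since $\sum c_l\hat U_l-\hat U=\hat W-(0,t\sum[\cD,c_l]U_l)$. Taking $n=1$ and $c_1=\omega$ gives $\|\hat U'-\omega\hat U\|\lesssim\tau(\|\omega\hat U\|+\nor{\omega Z})$. As $\|\hat U'\|\lesssim\nor{\omega Z}$, statement ii) follows by absorption.
\end{proof}

The choices $\cD=\d$ and $\cD=D$, with $B=\Id$, give the resolvents $(1+t^2\cL)^{-1}$ and
\[
\vec R_t=(1+t^2\vec\cL)^{-1}.
\]
For all $t>0$ we put $q_t(\xi)=t\|\vec R_t\xi\|_{\HH}$. By the spectral theorem,
\begin{equation}\label{eq:q}
q_t(\xi)\le\min\{\nor\xi,t\nH\xi\},\qquad\sum_{i\ge0}q_{4^it}(\xi)^2\lesssim\nor\xi^2 .
\end{equation}
The choice $\cD=\d$, $B=\Id\oplus A$, with datum $(0,A\xi)$, gives the solution
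\[
V=\Theta_t\xi:=t(1+t^2L)^{-1}\d^*A\xi .
\]
With $\hat V=(V,t\d V)$, we have
\begin{equation}\label{eq:theta}
\|\hat V\|\lesssim\nor\xi,\qquad t\,\d^*A(\xi-t\d V)=V,\qquad\nor{\Theta_t\d f}=\nor{tL(1+t^2L)^{-1}f}\le\tfrac2t\nor f .
\end{equation}

\subsection{Bellman functional}

Let $N\eta=(\d^*A\eta,\d\eta)$, defined for $\eta\in D(\d)$ with $A\eta\in D(\d^*)$. From now on $\cD(\eta,\zeta)=(N\eta,D\zeta)$. For $\xi\in L^2(T^*\X)$ and $0<t\le\tau$ we define
\[
\bell_t(\xi)=\min_{(\eta,\zeta)\in D(\cD)}\Big\{\nor{\eta-\xi}^2+\nor{\eta-\zeta}^2+t^2\nor{\cD(\eta,\zeta)}^2\Big\}.
\]
The minimizer $U_t\xi$ is the solution, in the sense of Section \ref{sec:resolvents}, for $B_0(\eta,\zeta)=(2\eta-\zeta,\zeta-\eta)$, $B_1=\Id$ and the datum $Z^0=(\xi,0)=B_0(\xi,\xi)$, $Z^1=0$. It has the form
\[
U_t\xi=(S_t\xi,\vec R_tS_t\xi),
\]
where $S_t$ is a non-negative self-adjoint contraction. We consider the seminorm
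\[
Q_t(\xi)=t\nor{\cD U_t\xi}=\big(t^2\nor{NS_t\xi}^2+q_t(S_t\xi)^2\big)^{1/2}.
\]

\begin{lemma}\label{lem:bellman}
\begin{enumerate}[i)]
\item For $\xi\in L^2(T^*\X)$,
\[
Q_t(\xi)\le\nor\xi,\qquad\sum_{k\ge l}Q_{t_k}(\xi)^2\le2\bell_{t_l}(\xi),\qquad\nor{S_t\xi-S_{t/4}\xi}\le2Q_t(\xi).
\]
\item For $\xi\in\HH$, $V=\Theta_t\xi$ and every $t$-weight $\omega$,
\[
\bell_t(\xi)^{1/2}\lesssim\|\hat V\|+t\nH\xi,\qquad\nor{\omega\big(U_t\xi-(\xi,\xi)\big)}\lesssim\|\omega\hat V\|+t\nH\xi .
\]
\item For $\xi\in\HH$ we have $\nor\xi^2\lesssim(S_t\xi,\xi)+t^2\nH\xi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The competitor $0$ gives $Q_t(\xi)^2\le\bell_t(\xi)\le\nor\xi^2$. The competitor $U_t\xi$ gives
\[
\bell_{t/4}(\xi)\le\bell_t(\xi)-\tfrac{15}{16}Q_t(\xi)^2,
\]
and the second claim follows by telescoping. The difference $W=U_t\xi-U_{t/4}\xi$ satisfies
\[
(B_0W,W)+\tfrac1{16}t^2\nor{\cD W}^2=-\tfrac{15}{16}t^2(\cD U_t\xi,\cD W)\le4Q_t(\xi)^2+\tfrac1{16}t^2\nor{\cD W}^2,
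\]
which proves the third claim.

ii) Let $U^0=(\xi-t\d V,\xi)$. By \eqref{eq:theta}, $t\cD U^0=(V,t\d\xi,tD\xi)$. Using $U^0$ as a competitor gives the first bound. The difference $U_t\xi-U^0$ is the solution with datum $(B_0(t\d V,0),-t\cD U^0)$, so the second bound follows from Lemma \ref{lem:local} ii).

iii) Apply the Cauchy--Schwarz inequality for the positive form $(B\hat U,\hat W)$ to $U_t\xi$ and $U^0$. It gives $|(\xi,\xi-t\d V)|\lesssim(S_t\xi,\xi)^{1/2}(\nor\xi+t\nH\xi)$. Since $|(\xi,t\d V)|\lesssim t\nor{\d^*\xi}\nor\xi$, the claim follows.
\end{proof}

\begin{lemma}[inversion]\label{lem:inverse}
Let $\tau$ be small, $0<t\le\tau$ and $F\in\HH$. There is a unique $G\in D(\vec\cL)$ with
\begin{equation}\label{eq:inverse}
S_tG+t^2\vec\cL G=F .
\end{equation}
It satisfies $\nor G+t\nH G\lesssim\nor F$, and $\nor{\omega G}\lesssim\nor{\omega F}$ for every $t$-weight $\omega$. Moreover,
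\begin{equation}\label{eq:theta-Q}
\nor{\Theta_tF}\lesssim Q_t(G)+t\nH G+t\nH F .
\end{equation}
\end{lemma}

\begin{proof}
Existence, uniqueness and the first bound follow from Lemma \ref{lem:bellman} iii). Now test \eqref{eq:inverse} with $\omega^2G$. Lemma \ref{lem:local} ii) gives $\nor{\omega S_tG-S_t(\omega G)}\lesssim\tau\nor{\omega G}$. With the Leibniz rules we obtain
\[
(S_t(\omega G),\omega G)+t^2\nH{\omega G}^2\le\nor{\omega F}\nor{\omega G}+C\tau\big(\nor{\omega G}^2+t^2\nH{\omega G}^2\big).
\]
For small $\tau$, Lemma \ref{lem:bellman} iii) yields the weighted bound.

For $f\in D(\cL)$ we have $(\d^*G,\cL f)=(\Delta_{\mathrm H}G,\d f)$, so $\d^*G\in W^{1,2}(\X)$. Put $Y=t^2(\Delta_{\mathrm H}G-\d\d^*G)$. Then $(Y,\zeta)=t^2(\d G,\d\zeta)$ for $\zeta\in\HH$, and by density for $\zeta\in D(\d)$. Equation \eqref{eq:inverse} reads
\[
F=S_tG+t^2G+t^2\d\d^*G+Y .
\]
In particular $Y\in D(\d)$, and
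\[
\nor Y^2=t^2\big(\d G,\d(F-S_tG-t^2G)\big)\le t\nH G\big(t\nH F+Q_t(G)+t\nH G\big).
\]
We apply $\Theta_t$ to the four terms of $F$. For the first, $\nor{\Theta_tS_tG}\le t\nor{\d^*AS_tG}\le Q_t(G)$. For the other three we use \eqref{eq:theta}. This proves \eqref{eq:theta-Q}.
\end{proof}

We now fix $\tau=\tau(\lambda,\Lambda)$ so that the preceding lemmas hold. For every set $E$ of finite measure, \eqref{eq:lusin} then gives
\begin{equation}\label{eq:lusin-E}
\nor{c-g}+\nor{\delta\one_E}\lesssim t\nor{\d c}+t\,\mm(E)^{1/2}.
\end{equation}

\subsubsection*{Trace estimates}
We call $\xi_0,\dots,\xi_n\in\HH$ a \emph{Bessel system on $E$} if $\sum_l|\langle v,\xi_l\rangle|^2\le\one_E|v|^2$ a.e., for every $1$-form $v$. In that case, for every vector-valued function $c$ and every endomorphism field $T'$,
\begin{equation}\label{eq:bessel}
\Big|\sum_lc_l\xi_l\Big|\le\one_E|c|,\qquad\Big|\sum_l\d c_l\otimes\xi_l\Big|\le\one_E|\d c|,\qquad\sum_l|T'\xi_l|^2\le\one_E|T'|_{\HS}^2 .
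\end{equation}
The point of the next lemma is that $\mm(E)$ is counted once, and not once for each $l$.

\begin{lemma}\label{lem:trace}
Let $(\xi_l)$ be a Bessel system on a set $E$ of finite measure, and let $\omega$ be a $t$-weight. Then
\begin{align}
\sum_l\bell_{t_l}(\xi_l)&\lesssim\mm(E)+\sum_lt_l^2\nH{\xi_l}^2,\label{eq:trace1}\\
\sum_l\nor{\omega\big(U_t\xi_l-(\xi_l,\xi_l)\big)}^2&\lesssim\nor{\omega\one_E}^2+t^2\sum_l\nH{\xi_l}^2 .\label{eq:trace2}
\end{align}
\end{lemma}

\begin{proof}
Put $b=a\one_E$, so that $A\xi_l=b\xi_l+T\xi_l$. By Lemma \ref{lem:bellman} ii), it suffices to estimate $\hat V_l$, where $V_l=\Theta_{t_l}\xi_l$ for \eqref{eq:trace1} and $V_l=\Theta_t\xi_l$ for \eqref{eq:trace2}.

In the first case, the Lax--Milgram bound, the spectral theorem and \eqref{eq:rellich2} give in turn
\begin{align*}
\|\hat V_l\|^2&\lesssim\nor{T\xi_l}^2+\big\|t_l(1+t_l^2\cL)^{-1/2}\d^*(b\xi_l)\big\|^2\\
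&\lesssim\nor{T\xi_l}^2+\sum_{k\ge l}\nor{t_k(1+t_k^2\cL)^{-1}\d^*(b\xi_l)}^2\\
&\lesssim\nor{T\xi_l}^2+\sum_{k\ge l}t_k^2\nor{\d b_{t_k}\cdot\xi_l}^2+t_l^2\nH{\xi_l}^2 .
\end{align*}
Now sum over $l$, and use the Bessel property together with $\sum_kt_k^2\nor{\d b_{t_k}}^2\lesssim\nor b^2\lesssim\mm(E)$.

In the second case, \eqref{eq:rellich1} shows that $V_l$ is also the solution with datum
\[
\big(tb_t\,\d^*\xi_l-t\,\d b_t\cdot\xi_l,\ \ T\xi_l-t^2(\Hess b_t)\xi_l+\rho_l\big).
\]
By Lemma \ref{lem:local} ii) and the Bessel property,
\[
\sum_l\|\omega\hat V_l\|^2\lesssim\nor{\omega\one_E}^2+t^2\nor{\omega\,\d b_t}^2+t^4\nor{\omega\Hess b_t}^2+t^2\sum_l\nH{\xi_l}^2 .
\]
Applying \eqref{eq:bochner} to $\omega\,\d b_t$ gives $t^2\nor{\omega\Hess b_t}\lesssim\nor{\omega(b-b_t)}+t\nor{\omega\,\d b_t}$. Finally, $\nor{\omega b_t}+t\nor{\omega\,\d b_t}\lesssim\nor{\omega b}\lesssim\nor{\omega\one_E}$, again by Lemma \ref{lem:local} ii).
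\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The theorem follows from two propositions. The first takes the place of a Carleson measure estimate. It is used to prove the second, which is Kato's quadratic estimate for bounded forms. In both, $E$ is a set of finite measure and $n$ is arbitrary.

\begin{proposition}[embedding]\label{prop:embedding}
If $G_0,\dots,G_n\in\HH$ and $|G_k|\le\one_E$, then
\[
\sum_kQ_{t_k}(G_k)^2\lesssim\mm(E)+\sum_kt_k^2\nH{G_k}^2 .
\]
\end{proposition}

\begin{proposition}[bounded forms]\label{prop:bounded}
Let $F_0,\dots,F_n\in\HH$ and $\chi_0,\dots,\chi_n\in W^{1,2}(\X)$ satisfy $|F_k|\le1$, $0\le\chi_k\le\one_E$ and $\chi_kF_k=F_k$. Then
\[
\sum_k\nor{\Theta_{t_k}F_k}^2\lesssim\cN^2:=\mm(E)+\sum_kt_k^2\big(\nH{F_k}^2+\nor{\d\chi_k}^2\big)+\sum_{k<n}\nor{F_{k+1}-F_k}^2 .
\]
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
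Let $f\in W^{1,2}\cap L^\infty(\X)$ and $F_k=\d\h_{t_k^2}f$. Each $F_k$ is a bounded element of $\HH$. Put $F^*=\sup_k|F_k|$. By \eqref{eq:BE}, \eqref{eq:max} and the spectral theorem,
\begin{equation}\label{eq:F}
\nor{F^*}^2+\sum_k\big(t_k^2\nH{F_k}^2+\nor{F_{k+1}-F_k}^2\big)\lesssim\nor{\d f}^2 .
\end{equation}

\emph{Step 1: decomposition by size.} Let $\vartheta(s)=\min\{1,(s-1)_+\}$. For $\nu\in\mathbb Z$ put
\[
\beta_{k,\nu}=\vartheta(2^{-\nu}|F_k|),\qquad F_{k,\nu}=(\beta_{k,\nu}-\beta_{k,\nu+1})F_k,\qquad E_\nu=\{F^*>2^{\nu-1}\}.
\]
Then $F_k=\sum_\nu F_{k,\nu}$, and $F_{k,\nu}$ vanishes unless $2^\nu<|F_k|<2^{\nu+2}$. We have $\sum_\nu4^\nu\mm(E_\nu)\lesssim\nor{F^*}^2$. The chain and Leibniz rules give
\begin{equation}\label{eq:levels}
\sum_\nu\big(4^\nu\nor{\d\beta_{k,\nu}}^2+\nH{F_{k,\nu}}^2\big)\lesssim\nH{F_k}^2 .
\end{equation}
The pointwise maps $F_k\mapsto F_{k,\nu}$ are uniformly Lipschitz, and at most two of them are non-zero at a given vector. Hence $\sum_\nu|F_{k+1,\nu}-F_{k,\nu}|^2\lesssim|F_{k+1}-F_k|^2$. We apply Proposition \ref{prop:bounded} to the forms $2^{-\nu-2}F_{k,\nu}$, with $\chi_k=\beta_{k,\nu-1}$ and $E=E_\nu$. Multiplying by $4^\nu$, summing over $\nu$ and using \eqref{eq:F}, we get
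\begin{equation}\label{eq:step1}
\sum_{k,\nu}\nor{\Theta_{t_k}F_{k,\nu}}^2\lesssim\nor{\d f}^2 .
\end{equation}

\emph{Step 2: almost orthogonality.} We fix $k$ and drop it from the notation. We claim that
\begin{equation}\label{eq:step2}
\nor{\Theta_tF}^2\lesssim\sum_\nu\nor{\Theta_tF_\nu}^2+t^2\nH F^2 .
\end{equation}
Apply Lemma \ref{lem:lusin} to each $\beta_\nu$, obtaining $g_\nu$, $\delta_\nu$ and $\beta_\nu'$. For large $\nu$ we have $\beta_\nu=\beta'_\nu=g_\nu=0$ and $\delta_\nu=r$. Define
\[
\gamma_\nu=\max_{\mu\ge\nu}\beta'_\mu,\qquad\omega_\nu=\max_{\mu\ge\nu-1}\delta_\mu,\qquad e_\nu=\max_{\mu\ge\nu-1}\big(|\beta_\mu-g_\mu|+\delta_\mu-r\big),
\]
and $c_\nu=\big(2(\gamma_{\nu-1}-\gamma_{\nu+2})-1\big)_+$. Then $\omega_\nu$ is a $t$-weight and $t|\d c_\nu|\lesssim\omega_\nu\le r+e_\nu$. Since $\sum_\nu(\gamma_{\nu-1}-\gamma_{\nu+2})\le3$, at most five of the $c_\nu$ are non-zero at any point. By locality, the same holds a.e.\ for the $\d c_\nu$.

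The functions $\beta_\nu$ decrease with $\nu$, and where $F_\nu\ne0$ we have $\beta_{\nu-1}=1$ and $\beta_{\nu+2}=0$. So $|1-c_\nu|\le4(r+e_\nu)$ on that set. By \eqref{eq:lusin}, \eqref{eq:levels} and a geometric sum,
\[
\sum_\nu\nor{(r+e_\nu)F_\nu}^2\lesssim t^2\nor F^2+\sum_\nu4^\nu\sum_{\mu\ge\nu-1}t^2\nor{\d\beta_\mu}^2\lesssim t^2\nH F^2 .
\]
In particular $\|F-\sum c_\nu F_\nu\|\lesssim t\nH F$. Let $V_\nu=\Theta_tF_\nu$. For finite sums, Lemma \ref{lem:local} and the bounded overlap give
\[
\Big\|\Theta_t\sum_\nu c_\nu F_\nu\Big\|^2\lesssim\sum_\nu\big(\nor{V_\nu}^2+\|\omega_\nu\hat V_\nu\|^2+\nor{\omega_\nu F_\nu}^2\big)\lesssim\sum_\nu\big(\nor{V_\nu}^2+\nor{\omega_\nu F_\nu}^2\big).
\]
Passing to the limit proves \eqref{eq:step2}.

\emph{Step 3: conclusion.} By \eqref{eq:F}, \eqref{eq:step1} and \eqref{eq:step2}, $\sum_k\nor{\Theta_{t_k}F_k}^2\lesssim\nor{\d f}^2$. By \eqref{eq:theta} and the spectral theorem,
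\[
\sum_k\nor{\Theta_{t_k}(\d f-F_k)}^2\le4\sum_kt_k^{-2}\big\|f-\h_{t_k^2}f\big\|^2\lesssim\nor{\d f}^2 .
\]
The operators $(1+t_k^2L)(1+t^2L)^{-1}$ are uniformly bounded for $t_{k+1}\le t\le t_k$. Therefore
\[
\int_0^\tau\nor{tL(1+t^2L)^{-1}f}^2\frac{dt}t\lesssim\nor{\d f}^2 .
\]
By density and Fatou's lemma, this holds for all $f\in W^{1,2}(\X)$. For $M=1+L$ we have
\[
\nor{tM(1+t^2M)^{-1}f}\le\min\Big\{t\nor f+2\nor{tL(1+t^2L)^{-1}f},\ \tfrac2t\nor f\Big\}.
\]
So \eqref{eq:mcintosh} gives $W^{1,2}(\X)\subset D(\sqrt M)$ and $\|\sqrt Mf\|\lesssim\nor f_{W^{1,2}}$. The same holds for $M^*$. Thus, for $f\in D(M)$,
\[
\nor f_{W^{1,2}}^2\lesssim\Re\big(\sqrt Mf,\sqrt{M^*}f\big)\lesssim\big\|\sqrt Mf\big\|\nor f_{W^{1,2}} .
\]
Since $D(M)$ is a core for $\sqrt M$, the theorem follows for $K=-1$ and $\kappa=1$.

For general $K$ and $\kappa\ge K_-$ with $\kappa>0$, apply this case to $(\X,\sqrt\kappa\,\dist,\mm)$, which is an $\RCD(-1,\infty)$ space. If $\kappa=K_-=0$, let $\kappa\downarrow0$. This is allowed because $D(\sqrt{\kappa+L})=D(\sqrt L)$ and $\|\sqrt{\kappa+L}f-\sqrt Lf\|\lesssim\sqrt\kappa\nor f$ for maximal accretive $L$.
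\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:embedding}]
\emph{Step 1: a Bessel system that spans the $G_k$.} Define recursively
\[
\xi_k=(\Id-\Pi_{k-1})G_k,\qquad\Pi_k=\sum_{l\le k}\langle\cdot,\xi_l\rangle\xi_l,\qquad\Pi_{-1}=0 .
\]
Suppose that $0\le\Pi_{k-1}\le\Id$. The Cauchy--Schwarz inequality for $\Id-\Pi_{k-1}$ and the bound $|G_k|\le1$ give $|\langle v,\xi_k\rangle|^2\le\langle(\Id-\Pi_{k-1})v,v\rangle$, that is, $\Pi_k\le\Id$. The $\xi_k$ vanish outside $E$. We have
\begin{equation}\label{eq:span}
G_k=\xi_k+\sum_{l<k}c_l\xi_l,\qquad c_l=\langle G_k,\xi_l\rangle,\qquad|c|\le1 .
\end{equation}
By induction and Lemma \ref{lem:products}, $c\in W^{1,2}(\X;\CC^k)$ and $\xi_k\in\HH$. So $(\xi_k)$ is a Bessel system on $E$.

Let $\sigma_k^2=\sum_{l\le k}\nH{\xi_l}^2$. The product rule and \eqref{eq:bessel} give
\begin{equation}\label{eq:dc}
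\nor{\d c}\le\nH{G_k}+\sigma_{k-1}.
\end{equation}
Then \eqref{eq:products} gives $\nH{\xi_k}\le2\nH{G_k}+2\sigma_{k-1}$, and so $\sigma_k\le3\sigma_{k-1}+2\nH{G_k}$. Since $t_k=t_{k-1}/4$, it follows that
\begin{equation}\label{eq:sigma}
\sum_kt_k^2\sigma_k^2\lesssim\sum_kt_k^2\nH{G_k}^2 .
\end{equation}

\emph{Step 2: one scale.} Fix $k$ and write $t=t_k$. We claim that
\begin{equation}\label{eq:one-scale}
Q_t(G_k)^2\lesssim\sum_{l\le k}Q_t(\xi_l)^2+\epsilon^2,\qquad\text{where }\epsilon=t\big(\nH{G_k}+\sigma_k+\mm(E)^{1/2}\big).
\end{equation}
Apply Lemma \ref{lem:lusin} to the function $c$ in \eqref{eq:span}. By \eqref{eq:lusin-E} and \eqref{eq:dc}, $\nor{c-g}+\nor{\delta\one_E}\lesssim\epsilon$. Hence, by Lemma \ref{lem:bellman} i) and \eqref{eq:bessel},
\[
Q_t\Big(\sum_l(c_l-c_l')\xi_l\Big)\le\nor{(c-c')\one_E}\lesssim\epsilon .
\]
Here and below the sums run over $l<k$. Since $|c'|\le1$ and $t|\d c'|\le4$, Lemma \ref{lem:local} i) gives
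\[
Q_t\Big(\sum_lc'_l\xi_l\Big)\lesssim\Big(\sum_lQ_t(\xi_l)^2\Big)^{1/2}+t\Big\|\sum_l[\cD,c_l']U_t\xi_l\Big\| .
\]
To bound the last term, write $U_t\xi_l=(\xi_l,\xi_l)+Y_l$. By $t|\d c'|\le4\delta$ and \eqref{eq:trace2},
\[
t\Big\|\sum_l[\cD,c_l']Y_l\Big\|\lesssim\Big(\sum_l\nor{\delta Y_l}^2\Big)^{1/2}\lesssim\epsilon .
\]
Next, $[D,c'_l]\xi_l=(\d c'_l\wedge\xi_l,-\d c'_l\cdot\xi_l,0)$ and $[N,c'_l]\xi_l=(-a\,\d c'_l\cdot\xi_l-\d c'_l\cdot T\xi_l,\ \d c'_l\wedge\xi_l)$. With \eqref{eq:bessel} this gives
\[
\Big|\sum_l[\cD,c_l'](\xi_l,\xi_l)\Big|\lesssim\Big|D\sum_lc'_l\xi_l-\sum_lc'_lD\xi_l\Big|+\one_E|\d c'| .
\]
By \eqref{eq:products}, the $L^2$ norm of the right-hand side is $\lesssim\sigma_k+\nor{\one_E\d c'}\lesssim\epsilon/t$. This proves \eqref{eq:one-scale}.

\emph{Step 3: summation.} By Lemma \ref{lem:bellman} i) and \eqref{eq:trace1},
\[
\sum_k\sum_{l\le k}Q_{t_k}(\xi_l)^2\le2\sum_l\bell_{t_l}(\xi_l)\lesssim\mm(E)+\sum_lt_l^2\sigma_l^2 .
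\]
The proposition follows from \eqref{eq:one-scale} and \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Let $G_k$ solve \eqref{eq:inverse} with $t=t_k$ and $F=F_k$. For $j\ge0$ put
\[
\Sigma_{k,j}(\xi)=\sum_{i=0}^jq_{4^it_k}(\xi)^2,\qquad I_{k,j}=t_k^2\nH{G_k}^2+\Sigma_{k,j}(G_k),
\]
and
\[
I_j=\sum_{k=0}^nI_{k,j},\qquad J_j=\sum_{k=0}^nq_{4^jt_k}(G_k)^2 .
\]
Thus $J_j=I_j-I_{j-1}$ for $j\ge1$. By \eqref{eq:q} and Lemma \ref{lem:inverse},
\begin{equation}\label{eq:apriori}
I_{k,j}\lesssim\mm(E).
\end{equation}
The main task is to show that $I_0\lesssim\cN^2$.

\emph{Step 1: truncation.} Let $0\le j\le k$, $s=t_{k-j}$ and $G'=\vec R_sG_k$, so that $s\nH{G'}=q_s(G_k)$. By Lemmas \ref{lem:local} and \ref{lem:inverse}, there is $C_0=C_0(\lambda,\Lambda)\ge1$ such that
\begin{equation}\label{eq:C0}
\nor{\omega G'}\le C_0\nor{\omega F_k}\le C_0\nor{\omega\one_E}\qquad\text{for every $s$-weight }\omega .
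\end{equation}
With the notation of Lemma \ref{lem:products} iii), put $\tilde G_{k,j}=\chi_{k-j}(G')^{2C_0}$. Then $|\tilde G_{k,j}|\le2C_0\one_E$. We claim that
\begin{equation}\label{eq:truncation}
\|G'-\tilde G_{k,j}\|+s\|\tilde G_{k,j}\|_{\HH}\lesssim q_s(G_k)+s\nor{\d\chi_{k-j}}+s\,\mm(E)^{1/2}+\nor{F_k-F_{k-j}} .
\end{equation}
The second term on the left is handled by Lemma \ref{lem:products}. For the first, we estimate the effect of the two truncations.

Let $v=|G'-(G')^{2C_0}|=(|G'|-2C_0)_+$. Apply Lemma \ref{lem:lusin} to $v$ at scale $s$, and put
\[
\omega=\min\{1,|g|+\delta\},\qquad e=|v-g|,\qquad v_1=\min\{1,v\}.
\]
Then $v_1\le\omega+e$ and $\omega\le v_1+e+\delta$. Since $|G'|\ge2C_0$ where $v>0$, inequality \eqref{eq:C0} gives
\[
2C_0\nor{v_1}\le\nor{\omega G'}+2C_0\nor e\le C_0\nor{v_1}+3C_0\nor e+C_0\nor{\delta\one_E}.
\]
So $\nor{v_1}+\nor{\omega G'}\lesssim\nor e+\nor{\delta\one_E}$. Moreover $v\le\omega|G'|+e$. This is clear where $v=0$ or $\omega=1$, and elsewhere $|g|\le\omega\le\omega|G'|$. By \eqref{eq:lusin-E}, we conclude that $\nor v\lesssim q_s(G_k)+s\,\mm(E)^{1/2}$.

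Now apply Lemma \ref{lem:lusin} to $\chi=\chi_{k-j}$. With the new $g$ and $\delta$, put $\omega=\min\{1,|1-g|+\delta\}$ and $e=|\chi-g|$. Then $1-\chi\le\omega+e$ and $\omega\le1-\chi+e+\delta$. By \eqref{eq:C0},
\[
\nor{(1-\chi)(G')^{2C_0}}\le\nor{\omega G'}+2C_0\nor e\lesssim\nor{(1-\chi)F_k}+\nor e+\nor{\delta\one_E}.
\]
Since $(1-\chi)F_{k-j}=0$, another use of \eqref{eq:lusin-E} completes the proof of \eqref{eq:truncation}.

Let $W_j$ be the sum, over $j\le k\le n$, of the squares of the left-hand side of \eqref{eq:truncation}. We have shown that
\begin{equation}\label{eq:W}
W_j\lesssim J_j+(j+1)^2\cN^2 .
\end{equation}

\emph{Step 2: a Caccioppoli inequality in frequency.} Keep $j,k,s$ and $G'$ as above, and write $t=t_k$ and $G''=G_k-G'$. Let $x$ be the spectral variable of $t^2\vec\cL$, and let $m(x)=\min\{1,16^jx\}$. The multiplier that produces $G''$ from $G_k$ is $\approx m(x)$. The multiplier of the quadratic form $\Sigma_{k,j}$ is
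\[
\Sigma(x)=\sum_{i=0}^j\frac{16^ix}{(1+16^ix)^2}\approx\frac{m(x)}{1+x},\qquad\text{and}\qquad x+\Sigma(x)\approx(1+x)m(x),
\]
uniformly in $j$. By the spectral theorem it follows that, for every $Y\in L^2(T^*\X)$,
\begin{equation}\label{eq:spectral}
I_{k,j}\lesssim\nor{G''}^2+t^2\nH{G''}^2+q_s(G_k)^2,\qquad|(Y,G'')|^2\lesssim\Sigma_{k,j}(Y)\,I_{k,j} .
\end{equation}
Test \eqref{eq:inverse} with $G''$. Since $(DG',DG'')\ge0$, we get
\[
(S_tG'',G'')+t^2\nH{G''}^2\le\Re(F_k-S_tG',G'').
\]
Lemma \ref{lem:bellman} iii) and \eqref{eq:spectral} now give $I_{k,j}\lesssim q_s(G_k)^2+\Sigma_{k,j}(F_k-S_tG')$. By \eqref{eq:q},
\begin{equation}\label{eq:caccioppoli}
I_{k,j}\lesssim q_s(G_k)^2+\|G'-\tilde G_{k,j}\|^2+\Sigma_{k,j}(F_k)+\Sigma_{k,j}(S_{t_k}\tilde G_{k,j}).
\end{equation}

\emph{Step 3: hole filling.} We sum \eqref{eq:caccioppoli} over $j\le k\le n$. For $i\le j$, \eqref{eq:q} gives
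\[
q_{t_{k-i}}(F_k)\le\nor{F_k-F_{k-i}}+t_{k-i}\nH{F_{k-i}},
\]
so $\sum_k\Sigma_{k,j}(F_k)\lesssim(j+1)^3\cN^2$. Similarly, comparing $S_{t_k}$ with $S_{t_{k-i}}$ by Lemma \ref{lem:bellman} i),
\[
q_{t_{k-i}}(S_{t_k}\tilde G_{k,j})\le3\sum_{l=0}^iQ_{t_{k-l}}(\tilde G_{k,j}).
\]
For fixed $l\le j$, apply Proposition \ref{prop:embedding} to the sequence whose term of index $k-l$ is $\tilde G_{k,j}/(2C_0)$, the other terms being zero. It gives
\[
\sum_kQ_{t_{k-l}}(\tilde G_{k,j})^2\lesssim\mm(E)+16^{l-j}W_j .
\]
By Minkowski's inequality,
\[
\sum_k\Sigma_{k,j}(S_{t_k}\tilde G_{k,j})\lesssim\sum_{i=0}^j\big((i+1)^2\mm(E)+16^{i-j}W_j\big)\lesssim(j+1)^3\mm(E)+W_j .
\]
The constant in front of $W_j$ does not depend on $j$. By \eqref{eq:apriori}, the indices $k<j$ contribute $\lesssim j\,\mm(E)$ to $I_j$. Together with \eqref{eq:W}, this yields $C_1=C_1(\lambda,\Lambda)>1$ such that
\[
I_j\le C_1(I_j-I_{j-1})+C_1(j+1)^3\cN^2\qquad\text{for all }j\ge1 .
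\]
In other words, $I_{j-1}\le\theta I_j+(j+1)^3\cN^2$ with $\theta=1-1/C_1$. The sequence $(I_j)$ is bounded, by \eqref{eq:apriori}. Iterating, we obtain
\[
I_0\le\sum_{j\ge1}\theta^{j-1}(j+1)^3\cN^2\lesssim\cN^2 .
\]

\emph{Step 4: conclusion.} Since $\|G_k-\vec R_{t_k}G_k\|\le t_k\nH{G_k}$, we have
\[
Q_{t_k}(G_k)\le Q_{t_k}(\tilde G_{k,0})+\|\vec R_{t_k}G_k-\tilde G_{k,0}\|+t_k\nH{G_k}.
\]
By Proposition \ref{prop:embedding}, \eqref{eq:W} and $J_0\le I_0$, it follows that $\sum_kQ_{t_k}(G_k)^2\lesssim\cN^2$. The proposition is now a consequence of \eqref{eq:theta-Q}.
\end{proof}

\section{Proof of Corollary \ref{cor:stab}}\label{sec:stab}

As before, the case $\kappa=0$ follows by a limit, so let $\kappa>0$. Equip $W^{1,2}(\X)$ with the norm $(\nor{\d f}^2+\kappa\nor f^2)^{1/2}$. Let $z\in\CC$ be at distance less than $\lambda/(2\varepsilon)$ from $[0,1]$. Then $A_z=A+z(A'-A)$ satisfies \eqref{eq:A} with constants $\lambda/2$ and $\Lambda+\lambda/2$.

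The resolvents of $M_z=\kappa+L_{A_z}$ are holomorphic in $z$. Hence so is
\[
M_z^{-1/2}=\frac2\pi\int_0^\infty(s^2+M_z)^{-1}\,ds,
\]
as an operator on $L^2(\X)$. By Theorem \ref{thm:main}, $M_z^{-1/2}$ is an isomorphism from $L^2(\X)$ onto $W^{1,2}(\X)$, and it is uniformly bounded together with its inverse. So $M_z^{-1/2}$ and $M_z^{1/2}$ are holomorphic as operators between these two spaces. By Cauchy's estimate, their derivatives on $[0,1]$ have norm $\lesssim\varepsilon$. Integrating from $0$ to $1$ gives both claims. \qed

\section{Examples}\label{sec:examples}

\subsection{Finite-dimensional spaces}

Let $a\in L^\infty(\R^n;\CC)$ with $\Re a\ge\lambda$ and $|a|\le\Lambda$. Theorem \ref{thm:main} gives
\[
\big\|\sqrt{-\operatorname{div}(a\nabla)}\,f\big\|\approx\nor{\nabla f},
\]
with constants independent of $n$. The same holds on convex domains with Neumann conditions and on complete manifolds with non-negative Ricci curvature.

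On an $\RCD(K,N)$ space the cotangent module has dimension at most $N$ \cite{Han}, so $|A|_{\HS}\le\sqrt N\,|A|$. The theorem then covers all bounded elliptic coefficients, with constants that also depend on $N$. For $\R^n$ this is the theorem of \cite{AHLMT}.

\subsection{Log-concave measures and Wiener space}\label{sec:wiener}

A separable Hilbert space $H$ with a non-degenerate log-concave probability measure is an $\RCD(0,\infty)$ space, see \cite{ASZ,AGS}. An abstract Wiener space with its Cameron--Martin space $H$ is not literally one, because its distance can be infinite, but it can be reached by approximation.

\begin{corollary}
Let $\gamma$ be a non-degenerate log-concave probability measure on $H$, or the Gaussian measure of an abstract Wiener space with Cameron--Martin space $H$. Let $A$ be a measurable field of operators on the complexification of $H$ that satisfies \eqref{eq:A}. Let $L$ be the operator of the form $\int\langle A\nabla f,\nabla g\rangle_H\,d\gamma$. Then $D(\sqrt L)=W^{1,2}(\gamma)$ and $\|\sqrt Lf\|\approx\nor{\nabla f}$.
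\end{corollary}

\begin{proof}
Only the Wiener case needs an argument. Restrict the form to functions of the first $n$ Gaussian coordinates. The resulting operator $L_n$ acts on Gaussian $\R^n$. Its coefficients are the conditional expectation of the compression of $A$ to $\CC^n$, so they satisfy \eqref{eq:A}. The resolvents of $L_n$ are Galerkin approximations of those of $L$, and therefore converge strongly.

Let $\kappa>0$ and let $f$ be a smooth cylindrical function. Theorem \ref{thm:main} bounds the integral in \eqref{eq:mcintosh} for $M=\kappa+L_n$ by $C(\nor{\nabla f}^2+\kappa\nor f^2)$. By Fatou's lemma and density, the same bound holds for $M=\kappa+L$ and all $f\in W^{1,2}(\gamma)$. We conclude as in Step 3 of the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{Bounded coefficients do not suffice}\label{sec:counter}

The following observation combines \cite{Mc72} with the reduction to linear functions from \cite{MvN}. Let $\Gamma$ be a positive diagonal $n\times n$ matrix, and let $\gamma$ be the probability measure on $\R^n$ with density proportional to $e^{-|\Gamma x|^2/2}$. This is an $\RCD(0,\infty)$ space. For a constant matrix $A$, the linear functions $f_v(x)=\Gamma v\cdot x$, $v\in\CC^n$, satisfy
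\[
\nor{f_v}=|v|,\qquad\nor{\d f_v}=|\Gamma v|,\qquad L_Af_v=f_{\Gamma A\Gamma v}.
\]
Suppose that Theorem \ref{thm:main} held with the operator norm in \eqref{eq:A}. Then $|(\Gamma A\Gamma)^{1/2}v|\le C|\Gamma v|$, uniformly in $n$ and $\Gamma$. In a suitable orthonormal basis, the restriction of a coercive sectorial form to a finite-dimensional subspace is of the type $\Gamma A\Gamma$, with $\Re A=\Id$ and $|A|$ bounded in terms of the sector. The Galerkin argument of Section \ref{sec:wiener} would then give the square root property for every closed coercive sectorial form on a separable Hilbert space. This contradicts \cite{Mc72}.

\end{document}
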